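# Quantum cohomology of affine flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the quantum cohomology rings of the affine flag variety and of the affine Grassmannian of every simple, simply connected group. The structure constants are Gromov–Witten invariants, the product is associative, and its non-equivariant structure constants are nonnegative. We prove a quantum Chevalley formula, which has a new term in imaginary degree, and we present the whole ring by the integrals of the periodic Toda lattice. As an application we obtain a closed formula for the Nekrasov partition function of pure gauge theory, for every simple gauge group and instanton number.

## 1. Introduction

### What was known

Givental and Kim [GK, Kim] showed that the relations in the quantum cohomology of $G/B$ are the integrals of the open Toda lattice. Guest and Otofuji [GO] found the periodic Toda lattice in the quantum cohomology of the affine flag variety $X$ of $SL_n$, *assuming* that this ring can be defined. Mare [Ma] treated types $A,B,C$ under a similar assumption. Braverman [Br] computed a candidate for the $J$-function of $X$, noting that the Gromov–Witten theory had not been constructed.

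The best unconditional result I know is due to Mare and Mihalcea [MM]. Using curve neighborhoods, they defined quantum Chevalley operators on $H^*(X)[q]$. These commute modulo $q^c$, where $c$ is the imaginary coroot, but they do not commute exactly, even for $SL_2$. Mare and Mihalcea obtained rings on two subspaces: on $H^*(G/B)[q]$, with the periodic Toda relations, and on the subring generated by divisors, modulo $q^c$. To my knowledge, no quantum product on all of $H^*(X)$ has been constructed, even modulo $q^c$.

This paper constructs the product and computes it.

### Notation

Let $G$ be a simple, simply connected complex group of rank $r$, with maximal torus $T_0\subset B$, Weyl group $W_0$ and highest root $\theta$. Normalize the invariant form by $(\theta^\vee,\theta^\vee)=2$. Put
$$I=\{g\in G[t]:g(0)\in B\},\qquad X=G[t^{\pm1}]/I,\qquad Gr=G[t^{\pm1}]/G[t].$$
The torus $T=T_0\times\mathbb C^*$ includes loop rotation.

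The affine Weyl group is $W$, with identity $e$. The simple roots are $\alpha_0=\delta-\theta,\alpha_1,\dots,\alpha_r$, the fundamental weights are $\omega_i$, and $c=\alpha_0^\vee+\theta^\vee$. The class $t_\mu\in W$ of $t^\mu$ acts on weights of $T_0$ by $\lambda\mapsto\lambda+\langle\lambda,\mu\rangle\delta$.

Let $S=H_T^*(\mathrm{pt};\mathbb Q)$, with fraction field $K$. The Schubert varieties are $X_w$, and $\sigma_w\in H_T^*(X)$ is the dual basis. All degrees are complex degrees.

For $\beta=\sum\beta_i\alpha_i^\vee\ge0$ put $|\beta|=\sum\beta_i$ and $q^\beta=\prod q_i^{\beta_i}$. Thus $|c|=h^\vee$ is the dual Coxeter number. Define
$$k(\beta)=\max\{k:\beta-kc\ge0\},\qquad \kappa=-q^c/\delta,$$
$$\Lambda=S[q_0,\dots,q_r,\kappa]/(q^c+\delta\kappa)\subset K[q].$$
Here $\deg q_i=2$ and $\deg\kappa=2h^\vee-1$.

### Results

Let $\widetilde X_w\to X_w$ be a Bott–Samelson resolution.

**Theorem A (existence).** *The genus zero stable maps $f:(C,p_0,p_1,p_2)\to X$ of degree $\beta$, with a lift of $f(p_0)$ to $\widetilde X_w$, are the points of a proper Deligne–Mumford stack. It carries a natural equivariant virtual class of dimension $\ell(w)+2|\beta|-k(\beta)$. If $k(\beta)=0$, the stack is smooth and this is its fundamental class.*

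*Let $N_{uv}^{w,\beta}\in S$ be the integral of $ev_1^*\sigma_u\,ev_2^*\sigma_v$ over this class. Then*
$$\sigma_u*\sigma_v=\sum_{w,\beta}N_{uv}^{w,\beta}\;q^{\beta-k(\beta)c}\,\kappa^{k(\beta)}\,\sigma_w$$
*is a finite sum. It makes $QH_T^*(X)=H_T^*(X)\otimes_S\Lambda$ a graded, commutative, associative, unital deformation of $H^*_T(X)$. The non-equivariant limits of the $N_{uv}^{w,\beta}$ are nonnegative. The same holds for $Gr$, with $\beta\in\mathbb Z_{\ge0}c$ and $\Lambda=S[\kappa]$.*

Setting the equivariant parameters to zero gives a ring $QH^*(X)$ over $\mathbb Q[q,\kappa]/(q^c)$.

**Theorem B (Chevalley formula).** *In $QH_T^*(X)$,*
$$\sigma_{s_i}*\sigma_w=\sigma_{s_i}\sigma_w+\sum_\gamma\langle\omega_i,\gamma^\vee\rangle\,q^{\gamma^\vee}\sigma_{ws_\gamma}+\langle\omega_i,c\rangle\,\kappa\sum_\nu\sigma_{wt_\nu}.$$
*The first sum is over positive real roots $\gamma$ with $\ell(ws_\gamma)=\ell(w)+1-2|\gamma^\vee|$. The second is over $\nu\in W_0\theta^\vee$ with $\ell(wt_\nu)=\ell(w)+2-2h^\vee$.*

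The first two terms give the operator of [MM]. The third is new, and it restores commutativity.

Let $f_1,\dots,f_r$ be homogeneous generators of the $W_0$-invariant polynomials on $\operatorname{Lie}T_0$, with $f_1(p)=(p,p)$. Let $H_j(p,q)$ be the homogeneous integrals of the periodic Toda lattice, normalized by $H_j(p,0)=f_j(p)$. Thus
$$H_1=(p,p)-\sum_{i=0}^r(\alpha_i^\vee,\alpha_i^\vee)\,q_i .$$
Let $x_1,\dots,x_r\in H_T^2(X)$ be the Chern classes attached to the fundamental weights of $G$, and let $a_i=x_i|_e$.

**Theorem C (presentation).** *There are classes $y_j$ of degree $\deg f_j-1$ such that*
$$QH_T^*(X)=\Lambda[x_1,\dots,x_r,y_1,\dots,y_r]\big/\big(H_j(x,q)-f_j(a)-\delta y_j\big)_{1\le j\le r}.$$
*The $S[q]$-subalgebra $\mathcal R$ generated by the $x_i$ and $y_j$ is free over $S[q]$, and $QH_T^*(X)=\mathcal R\otimes_{S[q]}\Lambda$. The non-equivariant limit of $\mathcal R$ is $\mathbb Q[q,x,y]/(H_1,\dots,H_r)$, a flat deformation of $H^*(X)$ over $\mathbb Q[q]$.*

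For $SL_n$, the subalgebra of this last ring generated by the divisors $x_i,y_1$ is the ring predicted in [GO].

Now view classes on $Gr$ as functions of the fixed points $t^\mu$, and view $K$ as the rational functions of $(\xi,\delta)\in\operatorname{Lie}T$. The Schubert divisor is
$$\sigma(\mu)=(\xi,\mu)+\tfrac12\delta(\mu,\mu).$$
Define a difference operator by
$$(Z\phi)(\mu)=\sum_{\nu\in W_0\theta^\vee}V_\nu(\xi+\delta\mu)\big(\phi(\mu+\nu)-\phi(\mu)\big),$$
$$V_\nu(\xi)=\prod_\alpha\ \prod_{0\le j<\langle\alpha,\nu\rangle}\frac1{\alpha(\xi)+j\delta},$$
where $\alpha$ runs over the roots of $G$.

**Theorem D (affine Grassmannian).** *In $QH_T^*(Gr)$ we have $\sigma*\phi=\sigma\phi+\kappa Z\phi$. The class-one Whittaker function intertwines the operator $2\delta\,\sigma*{}+(\xi,\xi)$ with the quantum periodic Toda Hamiltonian, as in (8) below.*

Let $\mathcal U^d$ be the Uhlenbeck space of framed $G$-instantons of charge $d$ on $\mathbb C^2$ [BFG]. Give $\mathbb C^2$ the tangent weights $\epsilon_1=\hbar$ and $\epsilon_2=-\delta$. The Nekrasov partition function is $\sum_dQ^d\mathcal Z_d$, where $\mathcal Z_d=\int_{\mathcal U^d}1$ [Br].

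**Theorem E (instanton counting).** *For every $G$ and $d$,*
$$\mathcal Z_d=\frac1{\epsilon_2^{\,d}}\left(Z\,\frac1{\epsilon_1-\sigma}\,Z\,\frac1{2\epsilon_1-\sigma}\cdots Z\,\frac1{d\epsilon_1-\sigma}\,1\right)(0).$$
*Suppose that $\epsilon_2\neq0$ and $\epsilon_1/\epsilon_2\notin\mathbb R_{\le0}$, that $\alpha(\xi)\notin\mathbb Z\epsilon_2$ for all roots $\alpha$, and that $\sigma(\mu)\notin\mathbb Z_{>0}\epsilon_1$ for all $\mu$. Then the partition function is entire in $Q$.*

Earlier descriptions of $\mathcal Z_d$ include sums over partitions for $SL_n$ [Ne], $W$-algebra Whittaker vectors in simply-laced types [BFN], and computations based on the blow-up recursion [NY, KeS]. For convergence in the unitary case see [ABT].

### Method

Stable maps to Kashiwara's thick flag scheme have smooth moduli spaces, which need not be proper. We show that they are proper over an affine space of dimension $k(\beta)$, which records jumping lines. The use of bundles on a surface and their jumping lines comes from [At, FGK, BFG]. Curve neighborhoods are used as in [MM], and Gaitsgory's degeneration [Ga] produces the new Chevalley term.

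Sections 2–4 are written for $X$. They apply equally to $Gr$: omit the $B$-reduction, replace $W$ by $W/W_0$, and write degree $d$ as $dc$.

## 2. Finite-dimensional models

We recall some standard facts [Ka, KaS, Ku, BFG].

The thick flag scheme $\mathbb X=G((t^{-1}))/I$ is separated and of infinite type. It classifies triples $(E,b,\tau)$, where $E$ is a $G$-bundle on $\mathbb P^1$, $b$ is a $B$-reduction at $0$, and $\tau$ is a trivialization on the formal neighborhood of $\infty$. The ind-variety $X\subset\mathbb X$ is the locus where $\tau$ extends to $\mathbb P^1\setminus\{0\}$. Each $X_w$ is closed in $\mathbb X$.

Let $U^-\subset G[[t^{-1}]]$ be the pro-unipotent radical of the opposite Iwahori subgroup. The orbit closure $\mathbb X^w=\overline{U^-w}$ has codimension $\ell(w)$. The degree of a curve in $\mathbb X$ is $\sum\beta_i\alpha_i^\vee$, where $\beta_i$ is its intersection number with $\mathbb X^{s_i}$.

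The affine charts $wU^-e\cong wU^-w^{-1}$ cover $\mathbb X$. The chart at $w$ is the nonvanishing locus of an extremal Plücker coordinate $\Delta_w$, a section of $\mathcal O(\sum_i\mathbb X^{s_i})$.

The irreducible $T$-invariant curves in $X$ join $w$ to $ws_\gamma$, for $\gamma$ a positive real root. There is one for each such pair of points, and it has degree $\gamma^\vee$. Finally, $\sigma_{s_i}|_w=\omega_i-w\omega_i$.

For a finite lower Bruhat ideal $F\subset W$, let
$$\Omega=\bigcup_{w\in F}wU^-e=\bigsqcup_{w\in F}U^-w .$$
Let $U_N\subset G[[t^{-1}]]$ be the $N$-th congruence subgroup. Take $N$ so large that $U_N\subset wU^-w^{-1}$ for all $w\in F$.

**Lemma 1.** *The quotient $Y=U_N\backslash\Omega$ is a smooth quasi-projective variety with $Y^T=F$. Moreover:*

*(a) A family of maps from pointed genus zero prestable curves $(C,p_0)$ to $Y$ lifts uniquely to $\Omega$, once a lift along $p_0$ is given.*

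*(b) For such a map $f$ of degree $\beta$, we have $H^1(C,f^*T_Y(-p_0))=0$ and $\deg f^*T_Y=2|\beta|$.*

*Proof.* The quotient of each chart is an affine space with one fixed point. The sections $\Delta_w$ are $U_N$-invariant, so these quotients glue along principal open sets. The line bundle descends to $Y$, and the nonvanishing loci of the $\Delta_w$ form an affine cover. Hence the line bundle is ample.

The map $\Omega\to Y$ is a torsor under a pro-unipotent group. Part (a) follows by dévissage from $H^0(C,\mathcal O)=\mathbb C$ and $H^1(C,\mathcal O)=0$, both of which hold in families.

The vector fields from $\mathfrak g[t^{\pm1}]$ generate the pullback of $T_Y$ to $\Omega$. By (a), $f^*T_Y$ is therefore globally generated. The vanishing in (b) follows from $H^1(C,\mathcal O(-p_0))=0$.

The $U^-$-orbits pave $Y$ by affine spaces, so $H_T^*(Y)$ embeds in $H_T^*(F)$. Comparing the weights of two charts gives
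$$c_1(T_Y)|_w-c_1(T_Y)|_e=2\sum_{\gamma>0,\ w^{-1}\gamma<0}\gamma=2\sum_i\sigma_{s_i}|_w .$$
This gives the degree. For $Gr$, the same computation gives $2h^\vee\sigma$. ∎

The subvarieties $\mathbb X^u$ define classes $\sigma_u\in H_T^*(Y)$ that extend the Schubert classes. By localization, every function $\phi:W\to K$ defines a class in $H_T^*(Y)\otimes K$.

## 3. Properness over the space of jumping lines

Let $\Sigma$ be a smooth projective $T$-variety with finitely many fixed points and an equivariant map to $X$. Let $M_n(\beta;\Sigma)$ be the stack of genus zero stable maps $f:(C,p_0,\dots,p_n)\to\mathbb X$ of degree $\beta$, with a lift of $f(p_0)$ to $\Sigma$.

Identify $\mathbb A^k$ with the space of monic polynomials $P(t)$ of degree $k$. Its tangent weights at the origin $P=t^k$ are $-\delta,\dots,-k\delta$.

Let $X^P$ classify triples $(E,b,\tau)$ in which $\tau$ trivializes $E$ away from the zeros of $tP(t)$. This is a Beilinson–Drinfeld family, and it is ind-projective over $\mathbb A^k$ [Zh2, §3.1]. Restricting $\tau$ gives maps $X^P\to\mathbb X$ that are injective on geometric points.

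Over a complex point of $\mathbb A^k$ the family factorizes:
$$X^P=X\times\prod_{s\ne0,\ P(s)=0}Gr .$$
So a map $f:C\to X^P$ has *factors* $f_0:C\to X$ and $f_s:C\to Gr$. Let $d_s\in\mathbb Z_{\ge0}$ be the degree of $f_s$. For $s=0$ this means the degree of the projection of $f_0$ to $Gr$. The degree of $f$ in $\mathbb X$ is
$$\beta=\deg f_0+\sum_{s\ne0}d_s\,c. \tag{1}$$
Indeed, the line bundles attached to weights of $T_0$ depend only on the factor at $0$. The determinant line bundle is the product of the determinant line bundles of the factors.

**Proposition 2.** *Let $M=M_n(\beta;\Sigma)$ and $k=k(\beta)$.*

*(a) $M$ is a separated Deligne–Mumford stack of finite type, and all its curves lie in one $\Omega$. It is smooth over $\Sigma$ of relative dimension $2|\beta|+n-2$. Maps with singular domain form a normal crossings divisor.*

*(b) There is a proper $T$-equivariant morphism $\eta:M\to\mathbb A^k$. Every $f$ factors through $X^{\eta(f)}$, and*
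$$\eta(f)=t^{\,k-\sum_{s\neq0}d_s}\prod_{s\ne0}(t-s)^{d_s}. \tag{2}$$
*In particular, the points of $\eta^{-1}(0)$ are exactly the stable maps to $X$.*

*Proof.* **Step 1: local structure.** For $\Omega$ containing the image of $\Sigma$, let $M^\Omega\subset M$ be the open substack of maps into $\Omega$. These substacks cover $M$. By Lemma 1(a),
$$M^\Omega=\overline M_{0,n+1}(Y,\beta)\times_Y\Sigma .$$
This is a separated Deligne–Mumford stack of finite type. By Lemma 1(b), it is smooth of relative dimension $2|\beta|$ over the product of $\Sigma$ and the stack of pointed prestable curves. Thus (a) will follow once we show that $M=M^\Omega$ for some $\Omega$.

**Step 2: construction of $\eta$.** Let $\mathcal C\to M$ be the universal curve. The universal map gives a $G$-bundle $\mathcal E$ on $\mathcal C\times\mathbb P^1$. Let $\mathcal F$ be the vector bundle associated with a faithful representation $R$.

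The derived direct image of $\mathcal F(-p_0)$ on $M\times\mathbb P^1$ is locally a two-term complex of free modules of equal rank. Let $\Theta$ be the zero scheme of its determinant.

A vector bundle of degree zero on each component of $C$ is trivial if and only if its twist by $-p_0$ is acyclic. This is clear for $\mathbb P^1$, and follows in general by induction, starting from the component containing $p_0$. Hence $\Theta$ misses $M\times\{\infty\}$. It is therefore defined by a monic polynomial in $t$ whose coefficients are regular functions on $M$.

Away from $\Theta$, the bundle $\mathcal F$ is pulled back from its restriction to $p_0$. So is $\mathcal E$, because $GL(R)/G$ is affine. So is $\tau$, because $G[[t^{-1}]]$ is affine. Since $f(p_0)\in X$, it follows that $\tau$ extends to the complement of $\Theta\cup\{t=0\}$. Thus every $f$ has factors $f_s$.

Fix $f$ and $s$. Near $s$, the bundle $\mathcal F$ contains the constant lattice $(t-s)^lR\otimes\mathcal O$ for large $l$. The quotient is a vector bundle $\mathcal Q$ on $C$ of degree $-md_s$, where $m$ is the Dynkin index of $R$. The constant lattice, twisted by $-p_0$, has zero derived direct image. Therefore
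$$\operatorname{mult}_s\Theta=-\chi(C,\mathcal Q(-p_0))=md_s .$$

By (1) we have $\sum_sd_s=\beta_0$ and $\sum_{s\ne0}d_s\le k$. So the equation of $\Theta$ at $f$ is $(t^{\beta_0-k}P)^m$, where $P$ is the right side of (2). In characteristic zero, the coefficients of $P$ are universal polynomials in the coefficients of this $m$-th power. They define the equivariant morphism $\eta$. Since $M$ is reduced, $\Theta$ has equation $(t^{\beta_0-k}\eta)^m$ on all of $M$.

**Step 3: existence of limits.** Let $\mathcal O$ be a discrete valuation ring with fraction field $L$. Take an $L$-point of $M$ whose image under $\eta$ is $P\in\mathcal O[t]$.

By Step 2, the stable map factors through the generic fibre of the ind-projective $\mathcal O$-scheme $X^P$. It thus factors through a projective $\mathcal O$-subscheme. After a finite extension of $L$, it extends to a stable map over $\mathcal O$.

Compose this extension with $X^P\to\mathbb X$. No further component is contracted, since this map is injective on geometric fibres. The point of $\Sigma$ extends because $\Sigma$ is proper. It still lifts $f(p_0)$ because $\mathbb X$ is separated. So $\eta$ satisfies the existence part of the valuative criterion.

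**Step 4: boundedness.** Loop rotation contracts $\mathbb A^k$. By Step 3, every $T$-orbit closure in $M$ contains a map into $X$, hence a map into some Schubert variety. That variety is projective, so the orbit closure contains a $T$-fixed map into $X$.

The image of a fixed map is a connected union of invariant curves of total degree at most $\beta$. It meets the finite image of $\Sigma^T$. There are finitely many such unions, because only finitely many positive real coroots are at most $\beta$.

Choose $\Omega$ containing all of them. The complement of $M^\Omega$ is closed and $T$-stable, and it contains no fixed map into $X$. It is therefore empty. This proves (a), and Step 3 now shows that $\eta$ is proper. ∎

## 4. Proof of Theorem A

The fixed locus $M^T$ lies in $\eta^{-1}(0)$, so it is proper. Hence $\int_M\omega\in K$ is defined by the localization formula. Such integrals commute with proper equivariant pushforward.

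Define the virtual class on the proper stack $\eta^{-1}(0)$ by the refined Gysin map:
$$[M]^{vir}=\frac1{k!}\,0^![M].$$
Pushing forward to $\mathbb A^k$ and localizing there gives, for $\omega\in H_T^*(M)$,
$$(-\delta)^k\int_M\omega=\int_{[M]^{vir}}\omega\ \in S. \tag{3}$$

For functions $\phi_i:W\to K$, define a new function by
$$\langle\phi_1,\dots,\phi_n\rangle_\beta(w)=\int_{M_n(\beta;\{w\})}\prod_{i=1}^nev_i^*\phi_i .$$
Put $\phi*\psi=\sum_\beta q^\beta\langle\phi,\psi\rangle_\beta$. This is a commutative product on $\operatorname{Fun}(W,K)[[q]]$, with constant term $\phi\psi$.

Forgetting a marked point other than $p_0$ is the universal curve, which is proper. So the usual proofs give $1*\phi=\phi$, and for $\beta\neq0$,
$$\langle\sigma_{s_i},\phi\rangle_\beta=\beta_i\,\langle\phi\rangle_\beta . \tag{4}$$

**Associativity.** The map $M_3(\beta;\{w\})\to\overline M_{0,4}$ is $T$-invariant. Hence the reduced boundary divisors $D(01|23)$ and $D(03|12)$ have the same equivariant class, as in [FP].

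The first divisor is the image, under a finite birational map, of
$$\bigsqcup_{\beta'+\beta''=\beta}M_2(\beta';\{w\})\times_Y\overline M_{0,3}(Y,\beta'').$$
This space is smooth over its first factor. Over a fixed component on which $ev_2=v$, its fixed locus is the product of that component with $M_2(\beta'';\{v\})^T$. The Euler classes of the normal bundles multiply.

So the integral of $\prod ev_i^*\phi_i$ over $D(01|23)$ is the coefficient of $q^\beta$ in $(\phi_1*(\phi_2*\phi_3))(w)$. In the same way, $D(03|12)$ gives $(\phi_1*\phi_2)*\phi_3$.

**Structure constants.** Every function has the pointwise finite expansion $\phi=\sum_w(\int_{X_w}\phi)\,\sigma_w$. Let $M=M_2(\beta;\widetilde X_w)$. Since $M$ is smooth over $\widetilde X_w$, localization and (3) give
$$\int_{X_w}\langle\sigma_u,\sigma_v\rangle_\beta=\int_Mev_1^*\sigma_u\,ev_2^*\sigma_v=(-\delta)^{-k(\beta)}N_{uv}^{w,\beta}.$$
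This is the product formula of Theorem A. It also shows that the resolution chosen does not matter.

The polynomial $N_{uv}^{w,\beta}$ is homogeneous of degree $\ell(u)+\ell(v)-\ell(w)-2|\beta|+k(\beta)$. Since $k(\beta)\le|\beta|$, this degree is negative for all but finitely many $(w,\beta)$. So the sum is finite, and $H_T^*(X)\otimes_S\Lambda$ is a graded subring.

**Positivity.** Non-equivariantly, $0^![M]$ is obtained by intersecting successively with $k$ principal effective divisors. At each step an irreducible cycle gives an effective cycle or zero. So $[M]^{vir}$ is represented by an effective rational cycle.

Its pushforward under $(ev_1,ev_2)$ is an effective cycle on some $X_z\times X_z$. A connected solvable group acts on this variety, and its orbits are the products of Schubert cells. By [FMSS], the cycle is rationally equivalent to a nonnegative combination of the classes $[X_u\times X_v]$. The coefficients are the non-equivariant $N_{uv}^{w,\beta}$. ∎

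## 5. Proof of Theorem B

For $u\in W$ put $(\partial_u\phi)(w)=\int_{wX_u}\phi$. These are the usual divided difference operators [Ku, Ch. 11]. We have $\partial_u\sigma_w=\sigma_{wu^{-1}}$ if $\ell(wu^{-1})=\ell(w)-\ell(u)$, and $\partial_u\sigma_w=0$ otherwise.

Every positive real root satisfies
$$\ell(s_\gamma)\le2|\gamma^\vee|-1. \tag{5}$$
This is clear for simple roots. Otherwise choose $i$ with $\langle\alpha_i,\gamma^\vee\rangle>0$ and apply induction to $s_i\gamma$. Call $\gamma$ *quantum* if equality holds in (5).

**Lemma 3.** *Let $\Gamma_d\subset Gr$ be the union of the images of the degree $d$ genus zero stable maps through the base point $o$. Then $\dim\Gamma_d\le d(2h^\vee-2)$, and $\Gamma_1$ is the closure of the orbit $G[t]\,t^{\theta^\vee}$.*

*Proof.* By Proposition 2, $\Gamma_d$ is the image of a proper stack under $ev_1$. It is $G[t]$-stable, so it is a finite union of orbits $G[t]\,t^\mu$. Such an orbit has dimension $\|\mu\|=\sum_{\alpha>0}|\langle\alpha,\mu\rangle|$.

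The fibre of $ev_1$ over $t^\mu\in\Gamma_d$ is proper, so it contains a $T$-fixed map. Thus $t^\mu$ is joined to $o$ by a chain of invariant curves of total degree at most $d$. Each curve changes $\mu$ by some $n\alpha^\vee$ and has degree $|n|(\alpha^\vee,\alpha^\vee)/2$.

A short coroot has $\|\alpha^\vee\|=2h^\vee-2$ and $(\alpha^\vee,\alpha^\vee)=2$. A long coroot is a sum of two short ones and has $(\alpha^\vee,\alpha^\vee)\ge4$. The bound follows from the triangle inequality. For $d=1$, the nonzero $\mu$ that occur are exactly the short coroots. ∎

**Proposition 4.** *For $\beta\ne0$,*
$$\langle\phi\rangle_\beta=\begin{cases}\partial_{s_\gamma}\phi&\text{if }\beta=\gamma^\vee\text{ with }\gamma\text{ quantum},\\ -\delta^{-1}\sum_{\nu\in W_0\theta^\vee}\partial_{t_\nu}\phi&\text{if }\beta=c,\\0&\text{otherwise.}\end{cases}$$

*Proof.* Both sides are compatible with left translation by $W$. So it suffices to compare their values at $e$.

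Let $M=M_1(\beta;\{e\})$, which is smooth of dimension $2|\beta|-1$. The map
$$g=(\eta,ev_1):M\to\mathbb A^k\times Y$$
is proper. Hence a connected component $M'$ contributes zero unless $g$ is generically finite on it.

A general point $f$ of $M'$ has domain $(\mathbb P^1,0,\infty)$. We distinguish three cases, according to which factors $f_s$ are nonconstant.

**Case 1: at least two factors are nonconstant.** Precompose one of them with $z\mapsto\zeta z$, for $\zeta\in\mathbb C^*$, and leave the others unchanged. This changes neither $\eta$ nor the values at the marked points.

The resulting family in $M'$ is nonconstant. Indeed, an isomorphism between two members is a rescaling of $z$ that preserves a second nonconstant factor. A nonconstant map is preserved by only finitely many rescalings. So $g$ is not generically finite, and $M'$ contributes zero.

**Case 2: only $f_0$ is nonconstant.** Then $\eta$ vanishes on $M'$, so $M'$ is proper and consists of maps to $X$. The positive root subgroups act on $M'$. Hence $ev_1(M')$ is a Schubert variety $X_u$. The contribution is zero unless $\ell(u)=2|\beta|-1$, which we now assume.

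A unipotent subgroup $N_u\subset I$ acts simply transitively on the open cell of $X_u$. The preimage of this cell in $M'$ is $N_u\times ev_1^{-1}(u)$. So the fibre $ev_1^{-1}(u)$ is reduced and finite, and its points are $T$-fixed.

Such a fixed map contains a chain of invariant curves from $e$ to $u$. Thus $u=s_{\gamma_1}\cdots s_{\gamma_j}$ with $\sum\gamma_i^\vee\le\beta$. By (5),
$$2|\beta|-1=\ell(u)\le2|\beta|-j .$$
Hence $j=1$, $\beta=\gamma^\vee$, $u=s_\gamma$, and $\gamma$ is quantum. The fibre is the single invariant curve from $e$ to $s_\gamma$, which has no automorphisms. The contribution is $\int_{X_{s_\gamma}}\phi$.

Conversely, let $\gamma$ be quantum. The $N_{s_\gamma}$-orbit of this two-pointed curve has dimension $2|\gamma^\vee|-1$, so it is dense in its component. Thus there is exactly one contributing component of this kind.

**Case 3: the only nonconstant factor is $f_s$, with $s\ne0$.** By (1) and (2), $\beta=kc$ and $\eta(f)=(t-s)^k$. Lemma 3 gives
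$$\dim g(M')\le1+k(2h^\vee-2).$$
Since $\dim M'=2kh^\vee-1$, the contribution is zero unless $k=1$.

Let $\beta=c$. Over $s\ne0$, the fibre of $\eta$ parametrizes two-pointed lines in $Gr$ with $p_0$ at $o$. A point of $\Gamma_1\setminus\{o\}$ lies on a unique line through $o$. So the union of the components in this case is birational, compatibly with $g$, to the closure $\mathcal S$ of $\mathbb C^*\times\{e\}\times\Gamma_1$ in the family $X^{t-s}$.

The variety $\mathcal S$ is the global Schubert variety of $\theta^\vee$ in Gaitsgory's degeneration [Ga]. It is projective and flat over $\mathbb A^1$. By Zhu's theorem [Zh1], its fibre over $0$ is reduced and equals $\bigcup_{\nu\in W_0\theta^\vee}X_{t_\nu}$. As in (3), the contribution is
$$\int_{\mathcal S}\phi=\frac1{-\delta}\sum_\nu\int_{X_{t_\nu}}\phi .\qquad∎$$

Since $\ell(t_\nu)=2h^\vee-2$, Theorem B follows from (4), (5) and Proposition 4.

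## 6. Proof of Theorem C

Let $g\mapsto g(x)$ be the ring homomorphism $S\to H_T^*(X)$ that sends a linear form $\lambda$ to the class $w\mapsto-w\lambda$. Then $g(x)|_e=g(a)$, and
$$\partial_{s_i}\big(g(x)\big)=\Big(\frac{g-s_ig}{\alpha_i}\Big)(x). \tag{6}$$

We use the classical presentation
$$H_T^*(X)=S[x,y^0]\big/\big(f_j(x)-f_j(a)-\delta y_j^0\big)_j . \tag{7}$$
It follows from $H_T^*(Gr)=S[y^0_1,\dots,y^0_r]$ [BF, Theorem 1] and the Leray–Hirsch theorem for $X\to Gr$.

Let $\lambda$ be a weight of $T_0$, so that $\langle\lambda,c\rangle=0$. By Theorem B, quantum multiplication by $\lambda(x)$ is
$$L_\lambda=\lambda(x)+\sum_{\gamma\text{ quantum}}\langle\lambda,\gamma^\vee\rangle q^{\gamma^\vee}\partial_{s_\gamma}.$$
These operators commute by Theorem A. By (6), they preserve the image of $S[q]$ and descend to $\mathcal P[q]$, where $\mathcal P=S/\delta$. On $\mathcal P$ the reflection $s_0$ acts as $s_\theta$. Hence on $\mathcal P[q]$ the $L_\lambda$ commute with multiplication by $\mathcal P^{W_0}$.

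**The Toda integrals.** Let $\mathcal D$ be the algebra generated by $\mathbb Q[q,\hbar]$ and commuting elements $p_\lambda$, linear in $\lambda$. Here $\hbar$ is central, and
$$[p_\lambda,q^\beta]=\hbar\langle\lambda,\beta\rangle q^\beta.$$
It acts on $\mathcal P[q,\hbar]$ by
$$p_\lambda=\hbar\sum_i\langle\lambda,\alpha_i^\vee\rangle q_i\frac{\partial}{\partial q_i}+L_\lambda .$$
These operators commute, because $\langle\lambda,\gamma^\vee\rangle\langle\lambda',\gamma^\vee\rangle$ is symmetric in $\lambda$ and $\lambda'$.

The map $\mathcal D\to\mathcal P[q,\hbar]$, $A\mapsto A\cdot1$, is unitriangular for the degree in $\mathcal P$. It is therefore bijective. Define $\widehat H_j\in\mathcal D$ by $\widehat H_j\cdot1=f_j$. Multiplication by $f_j$ commutes with $\mathcal D$, so $\widehat H_i\widehat H_j\cdot1=f_if_j$. Hence the $\widehat H_j$ commute.

We also have
$$p_\lambda p_{\lambda'}\cdot1=\lambda\lambda'+\sum_i\langle\lambda,\alpha_i^\vee\rangle\langle\lambda',\alpha_i^\vee\rangle q_i .$$
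This gives $\widehat H_1=(p,p)-\sum_i(\alpha_i^\vee,\alpha_i^\vee)q_i$. So the symbols $H_j=\widehat H_j|_{\hbar=0}$ are homogeneous, Poisson-commuting integrals of the periodic Toda lattice, and $H_j(p,0)=f_j(p)$.

These properties determine $H_j$. Indeed, take a minimal monomial $q^\beta$ in the difference of two such integrals. Then $\beta\neq0$ and $\{(p,p),q^\beta\}=0$, so $\beta$ is a positive multiple of $c$. This is impossible, because $\deg f_j$ is at most the Coxeter number, which is less than $2h^\vee=\deg q^c$.

**The presentation.** Evaluate $H_j(x,q)$ using the quantum product. The result is $H_j(L,q)\cdot1$. It lies in $H_T^*(X)[q]$, and by construction it is congruent to $f_j(x)$ modulo $\delta$. Therefore
$$y_j=\big(H_j(x,q)-f_j(a)\big)/\delta$$
lies in $H_T^*(X)[q]$ and reduces to $y_j^0$ at $q=0$.

We obtain a graded $\Lambda$-algebra map from the ring presented in Theorem C to $QH_T^*(X)$. By (7), it is an isomorphism modulo the positive-degree part of $\Lambda$. The target is free over $\Lambda$. Graded Nakayama now shows that the map is an isomorphism, as in [ST].

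Finally, $f_1(x),\dots,f_r(x)$ is a regular sequence. So the same generators and relations define a free $S[q]$-algebra. It embeds in its base change to $\Lambda$, and is therefore $\mathcal R$. ∎

## 7. The affine Grassmannian and instantons

### Proof of Theorem D

Repeat the proof of Proposition 4 for $Gr$, in degree $d$. Case 1 is unchanged. Case 2 contributes nothing, because $\dim\Gamma_d<2dh^\vee-1$. In Case 3 only $d=1$ contributes, and now $\mathcal S=\mathbb A^1\times\Gamma_1$.

The fixed points of $\Gamma_1$ are $o$ and the smooth points $t^\nu$, for $\nu\in W_0\theta^\vee$. The tangent weights at $t^\nu$ are the $\alpha+j\delta$ with $0\le j<\langle\alpha,\nu\rangle$. The contribution of $o$ is determined by $\int_{\Gamma_1}1=0$. Thus $\int_{t^\mu\Gamma_1}\phi=(Z\phi)(\mu)$.

It follows that $\langle\phi\rangle_1=-\delta^{-1}Z\phi$, and that $\langle\phi\rangle_d=0$ for $d>1$. By (4), $\sigma*\phi=\sigma\phi+\kappa Z\phi$.

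By homogeneity we may set $\delta=1$. Put $Q=q^c=-\kappa$. Let $F_\xi(z)$ be the class-one Whittaker function of the coroot system. It satisfies
$$\Big(\nabla_z^2-2\sum_{i=1}^re^{-(\alpha_i^\vee,z)}\Big)F_\xi=(\xi,\xi)F_\xi .$$
The quasi-minuscule case of [vDE, Theorem 3] states that
$$\sum_{\nu\in W_0\theta^\vee}V_\nu(\xi)\,(F_{\xi+\nu}-F_\xi)=C_G\,e^{(\theta^\vee,z)}F_\xi ,$$
where $C_G>0$ depends only on $G$. For $\Phi_z(\mu)=F_{\xi+\mu}(z)$, these two equations give
$$2\,\sigma*\Phi_z+(\xi,\xi)\Phi_z=\Big(\nabla_z^2-2\sum_{i=1}^re^{-(\alpha_i^\vee,z)}-2C_GQ\,e^{(\theta^\vee,z)}\Big)\Phi_z . \tag{8}$$
The operator on the right is the quantum periodic Toda Hamiltonian. ∎

**Example.** For $SL_2$, let $\sigma_n$ be the Schubert class of degree $n$ on $Gr$. Non-equivariantly,
$$\sigma_1*\sigma_n=(n+1)\sigma_{n+1}+\kappa\sigma_{n-2}.$$
So $A(z)=\sum\sigma_nz^n$ equals $\exp_*(\sigma_1z-\kappa z^3/3)$. The whole multiplication table is therefore
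$$A(z)*A(z')=e^{\kappa zz'(z+z')}A(z+z').$$

### Proof of Theorem E

We use two facts from [BFG].

- The space $\mathrm{Bun}^d$ of framed $G$-bundles of charge $d$ is the space of degree $d$ maps from $(\mathbb P^1,\infty)$ to the thick Grassmannian $(\mathbb Gr,o)$. It has dimension $2dh^\vee$.
- The Uhlenbeck space $\mathcal U^d$ is an irreducible affine variety. It contains $\mathrm{Bun}^d$ as an open subset whose complement has codimension at least two.

**Step 1: a resolution of $\mathcal U^d$.** Let $\mathcal G$ be the stack of one-pointed stable maps to $\mathbb P^1\times\mathbb Gr$ of degree $(1,d)$, with $p_0\mapsto(\infty,o)$. The proof of Proposition 2 applies to this target. It shows that $\mathcal G$ is smooth, that $\mathrm{Bun}^d$ is the complement of a normal crossings divisor in it, and that $\eta:\mathcal G\to\mathbb A^d$ is proper. All the curves lie in one $\mathbb P^1\times\Omega$.

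Map $\Omega$ to projective space by the sections $\Delta_w$, $w\in F$. Givental's main lemma [Gi] gives a morphism from $\mathcal G$ to the projective space of tuples $(P_w(z))$ of polynomials of degree at most $d$. A bubble of degree $b$ over $z_0$ becomes a common zero of order $b$ at $z_0$.

Let $\mathcal G^\circ$ be the locus with no bubble over $\infty$. It is the preimage of the affine chart $\mathbb A^l=\{\deg P_e=d\}$. Hence $\mathcal G^\circ\to\mathbb A^d\times\mathbb A^l$ is proper. Its Stein factorization is a proper map $\mathcal G^\circ\to\mathcal U'$ onto a normal affine variety.

The open set $\mathrm{Bun}^d$ is the preimage of the tuples without common zeros. It contains no complete curve, since it lies in $\mathcal U^d$. So it maps isomorphically onto an open subset of $\mathcal U'$.

A general point of a boundary divisor of $\mathcal G^\circ$ has one bubble, of some degree $b\ge1$. Its image in $\mathbb A^d\times\mathbb A^l$ is determined by the main component, the point $z_0$, and the degree $b$ factor that the bubble contributes to (2). So the image of the divisor has dimension at most
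$$2(d-b)h^\vee+1+b\le2dh^\vee-2 .$$

Therefore $\mathcal U'=\operatorname{Spec}\mathcal O(\mathrm{Bun}^d)$, which is the normalization of $\mathcal U^d$. We obtain a proper, birational, equivariant map $\mathcal G^\circ\to\mathcal U^d$. Thus $\mathcal Z_d=\int_{\mathcal G^\circ}1$.

**Step 2: localization.** Rotate $\mathbb P^1$ with weight $\hbar$ at $0$. The fixed locus in $\mathcal G^\circ$ is $M_0(d;\{o\})$, attached over $0$. Its normal bundle has Euler class $\hbar(\hbar-\psi_0)$, where $\psi_0$ is the cotangent class at $p_0$.

Define $J_0(\phi)=\phi(0)$, and for $d\ge1$,
$$J_d(\phi)=\int_{M_1(d;\{o\})}\frac{ev_1^*\phi}{\hbar-\psi_0}.$$
Localization and the string equation give $\mathcal Z_d=J_d(1)$.

**Step 3: recursion.** Since $\sigma(0)=0$, the divisor equation gives
$$\int_{M_2(d;\{o\})}\frac{ev_1^*\sigma\;ev_2^*\phi}{\hbar-\psi_0}=d\,J_d(\phi).$$
On this stack $\psi_0$ is the boundary divisor $D(0|12)$. Multiply by $\hbar$, write $\frac{\hbar}{\hbar-\psi_0}=1+\frac{\psi_0}{\hbar-\psi_0}$, and split the boundary as in §4. Using Theorem D, we get
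$$d\hbar\,J_d(\phi)=\sum_{d'=0}^dJ_{d'}\big(\langle\sigma,\phi\rangle_{d-d'}\big)=J_d(\sigma\phi)-\delta^{-1}J_{d-1}(Z\phi).$$
Thus $J_d=\epsilon_2^{-1}J_{d-1}\circ Z\circ(d\epsilon_1-\sigma)^{-1}$. Iterating gives the formula of Theorem E.

**Step 4: convergence.** Since $\alpha(\xi)\notin\mathbb Z\delta$, the coefficients of $Z$ are bounded. So $Z$ is a bounded operator for the supremum norm on functions of $\mu$.

Since $\hbar/\delta\notin\mathbb R_{\ge0}$, there is $C_1>0$ such that
$$\big|j\hbar-\tfrac12\delta(\mu,\mu)\big|\ge C_1\big(j+(\mu,\mu)\big)\qquad(j\ge1).$$
The term $|(\xi,\mu)|$ is less than half of this bound for all but finitely many $(j,\mu)$. By hypothesis no $j\hbar-\sigma(\mu)$ vanishes. Hence $|j\hbar-\sigma(\mu)|\ge C_2\,j$ for some $C_2>0$. The formula now gives $|\mathcal Z_d|\le C^d/d!$ for some $C$. ∎

For $SL_2$ and $d=1$ the formula gives
$$\mathcal Z_1=\frac{2}{\epsilon_1\epsilon_2\big((\epsilon_1+\epsilon_2)^2-\alpha(\xi)^2\big)},$$
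the equivariant volume of $\mathcal U^1=\mathbb C^2\times(\mathbb C^2/\pm1)$.
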